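\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\widehat{\mathbb C}}
\newcommand{\cD}{\overline{\mathbb D}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\supp}{supp}

\title[Counting functions and induced measures]{Counting functions and induced measures of analytic functions on the disk}
\author{Claude}
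\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sundberg \cite{Sundberg} asked which measures are the distribution of the boundary values of a bounded analytic function, and Bishop \cite{Bishop} found the answer for rotation invariant measures. We solve the problem in general. The solution follows from a pointwise description of all Nevanlinna counting functions of functions of bounded characteristic, which also gives an exact converse to Frostman's theorem on inner functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a non-constant meromorphic function of bounded characteristic on the unit disk $\D$, that is, a quotient of two bounded analytic functions. We normalize it by $f(0)=0$. The values of $f$ inside the disk and on the unit circle $\T$ are recorded by its \emph{Nevanlinna counting function} and its \emph{induced measure},
\[
N_f(w)=\sum_{f(z)=w}\log\frac1{|z|},\qquad \mu_f(E)=m(\{\zeta\in\T: f(\zeta)\in E\}).
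\]
Here $w\ne0$ is a point of the Riemann sphere $\Sph$, preimages are counted with multiplicity, $f(\zeta)$ is the radial limit, and $m$ is normalized arc length.

Both objects are basic in the study of the composition operator $C_\varphi g=g\circ\varphi$, where $\varphi$ is an analytic self-map of $\D$. On the Hardy space $H^2$ one has $\|C_\varphi g\|^2=\int|g|^2\,d\mu_\varphi$ for every polynomial $g$. The decay of $N_\varphi$ decides whether $C_\varphi$ is compact \cite{Shapiro} and whether it lies in a Schatten class \cite{LZ}. To produce examples from such criteria, one has to know which data come from a symbol. This leads to two inverse problems.

\begin{itemize}
\item[(\textbf{Q1})] Which functions are of the form $N_f$?
\item[(\textbf{Q2})] Which measures are of the form $\mu_f$ with $f\in H^\infty$, or with $f\in H^p$?
\end{itemize}

The problem (\textbf{Q2}) for $H^\infty$ was posed by Sundberg \cite{Sundberg}. It grew out of a question of Rudin: if the powers of $f\in H^\infty$ are orthogonal in $H^2$, must $f$ be a multiple of an inner function? Orthogonality means that $\mu_f$ is rotation invariant or, as Bourdon \cite{Bourdon} showed, that $N_f$ is essentially radial. Sundberg and Bishop independently found counterexamples. Sundberg also gave necessary conditions for a general measure to be induced and conjectured that they are sufficient. He proved that they make the measure a weak limit of induced measures. Bishop settled the radial case.

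\begin{thmA}\label{T:Bishop}
{\rm\cite{Bishop}} A rotation invariant probability measure $\mu$ on $\cD$ is induced by a non-constant $f\in H^\infty$ if and only if $\int\log(1/|z|)\,d\mu(z)<\infty$.
\end{thmA}

Weak approximation by induced measures is also available in several variables, by the theorems of Poletsky \cite{Poletsky} and of Bu and Schachermayer \cite{BS}. Recently Fu, Guo, Li and Qiu \cite{FGLQ} obtained an exact result for pairs of functions, the existence of independent inner functions. To our knowledge, (\textbf{Q1}) and (\textbf{Q2}) have remained open. In this paper we answer both.

As usual, \emph{quasi-everywhere} (q.e.) means outside a polar set, that is, a set of logarithmic capacity zero. Our first result concerns (\textbf{Q1}).

\begin{theorem}\label{T:counting}
For a function $N\colon\Sph\setminus\{0\}\to[0,\infty)$, the following are equivalent.
\begin{enumerate}[\hspace{0.5cm}\rm(a)]
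\item There is a non-constant meromorphic function $f$ of bounded characteristic with $f(0)=0$ and $N_f(w)=N(w)$ for every $w\neq0$.
\item $N$ is lower semicontinuous, $N(w)+\log|w|$ is bounded near $0$, and $N$ agrees q.e.\ with a subharmonic function on $\Sph\setminus\{0\}$.
\end{enumerate}
\end{theorem}

The range of $f$ is $\{0\}\cup\{N>0\}$. Thus the counting functions of self-maps of $\D$ are exactly the functions in (b) that vanish outside $\D$. That (a) implies (b) is classical; see \cite{Lehto,Rudin}. The new part is the converse.

The equality in (a) holds at every point, so exceptional values can be prescribed too. For a non-constant inner function $\theta$ and $a\in\D$, let $s_\theta(a)$ be the total mass of the singular measure in the factorization of $(\theta-a)/(1-\bar a\theta)$. Frostman \cite{Frostman} proved that the \emph{exceptional set} $\{s_\theta>0\}$ is polar. Universal covering maps show that every compact polar set occurs; see \cite{MP} for more on these sets.

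\begin{corollary}\label{C:Frostman}
A function $s\colon\D\to[0,\infty)$ equals $s_\theta$ for some inner function $\theta$ with $\theta(0)=0$ if and only if $s$ is upper semicontinuous, $s(a)\le\log(1/|a|)$ for all $a$, and $\{s>0\}$ is polar. In particular, the exceptional sets of inner functions are exactly the polar $F_\sigma$ subsets of $\D$.
\end{corollary}

Our second theorem answers (\textbf{Q2}), for the whole Smirnov class $N^+$. We derive the conditions from scratch and state them in our own form rather than Sundberg's. They involve the logarithmic potential
\[
p_\mu(w)=\int\log|z-w|\,d\mu(z),\qquad w\in\C.
\]

\begin{theorem}\label{T:measures}
Let $\mu$ be a probability measure on $\C$ with $\int\log^+|z|\,d\mu<\infty$. There is a non-constant $f\in N^+$ with $f(0)=0$ and $\mu_f=\mu$ if and only if
\begin{enumerate}[\hspace{0.5cm}\rm(i)]
\item $p_\mu(w)\ge\log|w|$ for every $w\in\C$;
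\item $p_\mu$ is bounded below near $0$;
\item the set of points at which $p_\mu$ is discontinuous is polar.
\end{enumerate}
The function $f$ is bounded if and only if $\mu$ has compact support. It lies in $H^p$, $0<p<\infty$, if and only if $\int|z|^p\,d\mu<\infty$.
\end{theorem}

Condition (i) says that $\mu$ is a Jensen measure for the origin. If $\mu$ is rotation invariant, then $p_\mu(w)=\int\log\max(|z|,|w|)\,d\mu(z)$, and we recover Theorem \ref{T:Bishop}. In general (iii) does not follow from (i) and (ii); see Example \ref{E:Jensen}. The three conditions are preserved by finite convex combinations, so these induced measures form a convex set.

The tool that we use resembles the slow Blaschke products with which Cruz-Zamorano, Dellepiane and Seco \cite{CDS}, following M.~M.~Jones, separate $H^2$ from weighted Hardy spaces. Their factors are $(z^k+a)/(1+az^k)$. For large $k$ such a factor is almost constant on a given compact subset of $\D$, while its boundary values are spread over a circle with a distribution that does not depend on $k$. One can therefore change the boundary values infinitely often and keep control inside the disk. We let the center and the radius of the circle depend on the boundary point, and pass from $g$ to $g+hz^k$. In this form the perturbation is the one behind \cite{BS,Poletsky}. To get from approximation to equality, we keep the counting functions strictly below the target and apply Baire's theorem, much as one does for differential inclusions \cite{DM}.

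Section \ref{sec:prelim} collects the potential theory that we need and describes the effect of one perturbation. Theorem \ref{T:counting} and Corollary \ref{C:Frostman} are proved in Section \ref{sec:proof}, and Theorem \ref{T:measures} in Section \ref{sec:measures}. Section \ref{sec:further} treats slowly growing solutions and functions of several variables. Some remaining questions are listed in Section \ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Potentials on the sphere}
A \emph{chart} is a coordinate on $\Sph$ obtained from the standard one by a rotation of the sphere. In any chart the chordal distance $[z,w]\le1$ is given by
\[
\log[z,w]=\log|z-w|-\kappa(z)-\kappa(w),\qquad \kappa(w)=\tfrac12\log(1+|w|^2).
\]
Uniform convergence of meromorphic functions refers to this distance. Let $\sigma$ be normalized spherical area. We write $\cP$ for the class of functions
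\[
u=c+P_\mu,\qquad P_\mu(w)=\int\log[z,w]\,d\mu(z),
\]
where $c\in\R$ and $\mu$ is a probability measure on $\Sph$. We put $\mu_u=\mu$ and give $\cP$ the topology of $L^1(\sigma)$. The following facts are standard. They follow from their planar versions in \cite{Ransford} by working in charts.

\begin{enumerate}[\hspace{0.3cm}\rm(P1)]
\item A function $u\not\equiv-\infty$ belongs to $\cP$ if and only if $u+\kappa$ is subharmonic in every chart. Then $\mu_u=\frac1{2\pi}\Delta(u+\kappa)$. Hence $\cP$ is convex, contains the constants, and is closed under finite maxima. An inequality between members of $\cP$ that holds almost everywhere holds everywhere.
\item $c_n+P_{\mu_n}\to c+P_\mu$ in $\cP$ if and only if $c_n\to c$ and $\mu_n\to\mu$ weakly. Since $\int P_\mu\,d\sigma=-1/2$, a closed subset of $\cP$ on which $\int u\,d\sigma$ is bounded is compact.
\item (Hartogs) Let $K$ be compact and let $J\colon K\to\R$ be lower semicontinuous. If $u_n\to u$ in $\cP$ and $u<J$ on $K$, then $u_n<J$ on $K$ for large $n$. Indeed, $\limsup u_n(w_n)\le u(w)$ whenever $w_n\to w$, because the kernel is upper semicontinuous.
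\item (Brelot--Cartan) An increasing sequence in $\cP$ that is uniformly bounded above converges q.e., and in $L^1(\sigma)$, to a member of $\cP$.
\item (Continuity principle) If $u\in\cP$ and the restriction of $u$ to $\supp\mu_u$ is finite and continuous, then $u$ is continuous on $\Sph$.
\item (Evans) Every non-empty compact polar set $F$ carries a probability measure $\lambda$ with $P_\lambda=-\infty$ on $F$.
\end{enumerate}
We also use that polar sets have zero length.

\subsection{Counting functions}
Let $o$ be the point of $\Sph$ whose standard coordinate is $0$, and put $L(w)=\log[o,w]$. Let $\cR$ be the class of non-constant functions $g$ that are meromorphic in a neighborhood of $\cD$ and satisfy $g(0)=o$. For $g\in\cR$ define
\[
J_g=T_g+P_{\mu_g}\in\cP,\qquad T_g=\frac1\pi\int_\D\frac{|g'|^2}{(1+|g|^2)^2}\log\frac1{|z|}\,dA .
\]
This does not depend on the chart. The first main theorem in the form of Ahlfors and Shimizu \cite[Chapter 1]{Hayman} states that
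\begin{equation}\label{eq:FMT}
J_g(w)=N_g(w)+L(w),\qquad w\ne o.
\end{equation}

\begin{lemma}\label{L:continuity}
For $g\in\cR$, the function $J_g$ is finite and continuous on $\Sph$. If $g_n\in\cR$ and $g_n\to g$ uniformly on a neighborhood of $\cD$, then $J_{g_n}\to J_g$ uniformly.
\end{lemma}

\begin{proof}
Clearly $T_{g_n}\to T_g$. Let $w_n\to w$ and $\zeta\in\T$, and let $d\ge0$ be the multiplicity with which $g$ takes the value $w$ at $\zeta$. By Hurwitz's theorem, near $\zeta$ we have
\[
\log[g_n(z),w_n]=\sum_{j=1}^d\log|z-z_{n,j}|+e_n(z),
\]
where $z_{n,j}\to\zeta$ and $e_n$ converges uniformly to the continuous function $\log[g(z),w]-d\log|z-\zeta|$. Hence $\log[g_n,w_n]\to\log[g,w]$ in $L^1(m)$, and $J_{g_n}(w_n)\to J_g(w)\in\R$. Both claims follow.
\end{proof}

Now let $f$ be any non-constant meromorphic function on $\D$ with $f(0)=o$, and write $f_r(z)=f(rz)$. By \eqref{eq:FMT} and continuity, $J_{f_r}$ increases with $r$. We set
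\[
J_f=\lim_{r\to1}J_{f_r}.
\]
This agrees with the earlier definition on $\cR$, and \eqref{eq:FMT} remains true for $f$. The function $f$ has bounded characteristic if and only if $\sup_rT_{f_r}<\infty$ \cite[Chapter 6]{Hayman}. Since $J_{f_r}\le T_{f_r}=\int J_{f_r}\,d\sigma+1/2$, this happens if and only if $J_f$ is bounded above. If $f$ is analytic, Jensen's formula gives, in the standard chart,
\begin{equation}\label{eq:Jensen}
J_f(w)+\kappa(w)=\lim_{r\to1}\int_\T\log|f_r-w|\,dm,\qquad w\in\C.
\end{equation}

\subsection{Terms of high degree}
Fix a chart and a bounded continuous function $\rho\colon\C\to[0,\infty)$. Let $\lambda_z$ be normalized arc length on the circle with center $z$ and radius $\rho(z)$. We take $\lambda_z=\delta_z$ if $\rho(z)=0$ or $z=\infty$. Put $c_z=\int\kappa\,d\lambda_z-\kappa(z)$ and $c_\infty=0$. The pair $(c_z,\lambda_z)$ depends continuously on $z\in\Sph$, and
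\begin{equation}\label{eq:kernel}
c_z+P_{\lambda_z}(w)=\log\max(|z-w|,\rho(z))-\kappa(z)-\kappa(w),\qquad z,w\in\C.
\end{equation}
For $u=c+P_\mu$ define
\[
u^\rho=c+\int(c_z+P_{\lambda_z})\,d\mu(z).
\]
By (P2), $u\mapsto u^\rho$ is a continuous map of $\cP$ into itself. For bounded $u$, \eqref{eq:kernel} gives
\begin{equation}\label{eq:spread}
u^\rho(w)=u(w)+\int_\C\log^+\frac{\rho(z)}{|z-w|}\,d\mu(z),
\qquad 0\le\int(u^\rho-u)\,d\sigma\le\tfrac12\|\rho\|_\infty^2 .
\end{equation}
If $\rho$ is a constant $\varepsilon>0$ and $K\subset\C$ is compact, the kernel in \eqref{eq:kernel} is continuous on $\Sph\times K$. Therefore
\begin{equation}\label{eq:uniform}
u_n\to u\text{ in }\cP\quad\Longrightarrow\quad u_n^\varepsilon\to u^\varepsilon\text{ uniformly on }K.
\end{equation}

The next lemma resembles the device from \cite[Section 2.2]{CDS}. It carries out the operation $u\mapsto u^\rho$ on functions, with almost no change inside the disk.

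\begin{lemma}\label{L:insert}
Let $G\subset\Sph$ be open. Let $g\in\cR$ satisfy $g(\cD)\subset G$ and have no pole on $\T$ in the chosen chart. Assume that for each $\zeta\in\T$ the closed disk with center $g(\zeta)$ and radius $\rho(g(\zeta))$ lies in $G$. Then there are $g_k\in\cR$ such that
\begin{enumerate}[\hspace{0.5cm}\rm(a)]
\item $g_k(\cD)\subset G$, $g_k\to g$ locally uniformly in $\D$, and $J_{g_k}\to J_g^\rho$ in $\cP$;
\item if $\rho$ is a constant $\varepsilon>0$, then $\liminf_k\min_K(J_{g_k}-J_g^\varepsilon)\ge0$ for every compact set $K\subset\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be a Laurent polynomial such that the closed disks with center $g(\zeta)$ and radius $|h(\zeta)|$, $\zeta\in\T$, lie in $G$. For large $k$, $hz^k$ is a polynomial vanishing at $0$. Put
\[
g_k(z)=g(z)+h(z)z^k .
\]
Then $g_k\to g$ locally uniformly in $\D$, and $g_k\in\cR$ for large $k$. The union of the disks above is compact. So there is $r<1$ such that, for $r\le|z|\le1$, the closed disk with center $g(z)$ and radius $|h(z)|$ lies in $G$. It contains $g_k(z)$. On $|z|\le r$ the convergence is uniform, and hence $g_k(\cD)\subset G$ for large $k$.

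The functions $g_k$ and $g$ have the same poles. For finite $w\ne o$, apply Jensen's formula to $(g_k-w)/(g-w)$, which equals $1$ at the origin. By \eqref{eq:FMT} and continuity we get
\begin{equation}\label{eq:difference}
J_{g_k}=J_g+p_{\mu_{g_k}}-p_{\mu_g}\qquad\text{on }\C.
\end{equation}
Testing on characters shows that the distribution of $(\zeta,\zeta^k)$ tends to $m\times m$. Thus $\mu_{g_k}$ tends weakly to the distribution $\nu$ of $g(\zeta)+h(\zeta)\xi$ on $\T^2$. The supports are uniformly bounded, so $p_{\mu_{g_k}}\to p_\nu$ in $L^1(\sigma)$. Integrating in $\xi$, we see that $J_{g_k}$ tends in $\cP$ to
\[
J_g(w)+p_\nu(w)-p_{\mu_g}(w)=J_g(w)+\int_\T\log^+\frac{|h(\zeta)|}{|g(\zeta)-w|}\,dm(\zeta).
\]
As $h\to\rho\circ g$ uniformly on $\T$, the assumption on $h$ is eventually satisfied and this function tends to $J_g^\rho$ in $L^1(\sigma)$. A diagonal sequence gives (a).

For (b) take $h=\varepsilon$, so that no diagonal sequence is needed. The function $g$ is Lipschitz on $\T$. Hence, for large $k$,
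\[
|g_k(e^{it})-g_k(e^{is})|\ge\tfrac12\varepsilon k|t-s|,\qquad |t-s|\le\frac{\pi}{2k}.
\]
Dividing $\T$ into $4k$ equal arcs, we obtain $m(\{|g_k-w|<t\})\le3t/\varepsilon$ for all $w\in\C$ and $t>0$. So $\int\log^+(\delta/|g_k-w|)\,dm\le3\delta/\varepsilon$ for $\delta>0$, that is,
\[
p_{\mu_{g_k}}(w)\ge\int\log\max(|z-w|,\delta)\,d\mu_{g_k}(z)-\frac{3\delta}\varepsilon .
\]
As $k\to\infty$, the integral converges uniformly on $K$ to a function that is at least $p_\nu$. Since $\delta$ is arbitrary, (b) follows from \eqref{eq:difference}.
\end{proof}

The assumption on the poles is harmless. It holds for $g_r$ when $r<1$ is close to $1$, and $J_{g_r}\to J_g$ uniformly by Lemma \ref{L:continuity}.

\section{Proof of Theorem \ref{T:counting}}\label{sec:proof}

We work with $J_f$, which is finite at $o$, in place of $N_f$.

\begin{definition}
A function $J\colon\Sph\to\R$ is \emph{admissible} if it is lower semicontinuous, $J\ge L$, and $J=u$ q.e.\ for some $u\in\cP$.
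\end{definition}

The function $u$ is determined by $J$. Its value at a point is the limit of its area means over small disks, and these are also the means of $J$. By lower semicontinuity,
\begin{equation}\label{eq:Jleu}
J\le u\quad\text{on }\Sph .
\end{equation}
In particular $J$ and $u$ are bounded. We shall prove the following slightly more precise form of Theorem \ref{T:counting}.

\begin{theorem}\label{T:J}
A function $J$ equals $J_f$ for some non-constant meromorphic $f$ of bounded characteristic with $f(0)=o$ if and only if $J$ is admissible. In that case $\mu_f=\mu_u$.
\end{theorem}

The proof has three ingredients. The first is a version of the weak approximation theorems in \cite{BS,Poletsky,Sundberg} in which the approximants stay close to a given function.

\begin{proposition}\label{P:weak}
Let $G\subset\Sph$ be open, and let $f\in\cR$ satisfy $f(\cD)\subset G$. Let $v\in\cP$ be continuous, with $v\ge J_f$ and $\{v>J_f\}\subset G$. Then there are $g_n\in\cR$ such that
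\begin{equation}\label{eq:approximants}
g_n(\cD)\subset G,\qquad g_n\to f\text{ locally uniformly in }\D,
\end{equation}
and $J_{g_n}\to v$ in $\cP$.
\end{proposition}

\begin{proof}
Let $\cK$ be the set of all limits in $\cP$ of sequences $J_{g_n}$, where $g_n\in\cR$ satisfy \eqref{eq:approximants}. It contains $J_f$, and it is closed by a diagonal argument. By (P1) and (P2), the set $\{u\in\cK:J_f\le u\le v\}$ is compact. Choose $u$ in this set with $\int u\,d\sigma$ maximal. We show that $u=v$.

The set $O=\{u<v\}$ is contained in $G$, and it is open because $u$ is upper semicontinuous. Suppose that $O$ contains a point of $\supp\mu_u$. Take a chart in which this point is $0$, and take $r>0$ such that $\Delta=\{|w|\le2r\}\subset O$. For $0<t<1$ let $\rho(z)=t\max(r-|z|,0)$.

Write $u=\lim J_{g_n}$ as above, where we may assume that $g_n$ has no pole on $\T$. Lemma \ref{L:insert}(a) applies to each $g_n$, and $J_{g_n}^\rho\to u^\rho$. A diagonal argument gives $u^\rho\in\cK$. By \eqref{eq:spread}, $u^\rho\ge u$, with equality outside $\Delta$, and $u^\rho\to u$ in $\cP$ as $t\to0$. By (P3), $u^\rho<v$ on $\Delta$ for small $t$, and then $J_f\le u^\rho\le v$ everywhere. But $\rho>0$ on a set of positive $\mu_u$-measure, so $\int u^\rho\,d\sigma>\int u\,d\sigma$. This contradicts the choice of $u$.

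Thus $u=v$ on $\supp\mu_u$, and $u$ is continuous by (P5). The function $v-u$ is continuous on $\Sph$. It is subharmonic in $O$, since $\mu_u(O)=0$, and it vanishes on the non-empty set $\Sph\setminus O$. By the maximum principle, $O$ is empty.
\end{proof}

The second ingredient is that an admissible function is the supremum of its continuous strict minorants in $\cP$. This holds even at the points where $J<u$.

\begin{lemma}\label{L:minorant}
Let $J$ be admissible, let $K\subset\Sph$ be compact, and let $c<\min_KJ$. There is a continuous $v\in\cP$ with $v<J$ on $\Sph$ and $v>c$ on $K$.
\end{lemma}

\begin{proof}
Since $\cP$ is closed under finite maxima, compactness reduces the claim to the case where $K$ is a point. Take a chart in which this point is $0$. Choose $\delta,R>0$ with $J>c+4\delta$ on $\{|w|\le R\}$.

The set $F=\{u-J\ge\delta\}$ is compact and polar. By (P6), there is $s\in\cP$ with $s\le0$ that equals $-\infty$ on $F$ and is finite and continuous off $F$. (If $F$ is empty, take $s=0$.) As $F$ has zero length, it misses some circle $\Gamma=\{|w|=r\}$ with $0<r<R$. For $0<\eta<1$ consider
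\[
v_1=(1-\eta)u+\eta s-2\delta\in\cP .
\]
Recall that $u$ is bounded and $u\ge J$. So for small $\eta$ we have $v_1\le u-\delta$ on $\Sph$ and $v_1>c+\delta$ on $\Gamma$. The first inequality gives $v_1<J$ off $F$, and on $F$ we have $v_1=-\infty$. Define
\[
v_2=\begin{cases}\max(v_1,c+\delta)&\text{on }\{|w|<r\},\\ v_1&\text{elsewhere.}\end{cases}
\]
By (P1) and the gluing theorem for subharmonic functions, $v_2\in\cP$. Moreover $v_2<J$ on $\Sph$, and $v_2\ge c+\delta$ near $0$.

Finally, let $v$ be the average of the rotations of $v_2$ with respect to a continuous probability density on the rotation group. Then $v$ is a continuous member of $\cP$. As the support of the density shrinks to the identity, $v\to v_2$ in $\cP$ and eventually $v(0)\ge c+\delta$. By (P3), eventually $v<J$ on $\Sph$ as well.
\end{proof}

Fix an admissible $J$, and consider
\[
\Omega=\{J>L\},\qquad \cA=\{g\in\cR: J_g<J\text{ on }g(\cD)\}.
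\]
The set $\Omega$ is open and contains $o$. By \eqref{eq:FMT}, $J_g\ge L$ with equality outside $g(\cD)$. Hence every $g\in\cA$ satisfies
\begin{equation}\label{eq:A}
g(\cD)\subset\Omega,\qquad J_g<J\text{ on }\Omega,\qquad J_g\le J\text{ on }\Sph .
\end{equation}
The class $\cA$ is not empty. Indeed, for $g(z)=\varepsilon z$ in the standard chart, \eqref{eq:Jensen} gives $J_g\le\log\varepsilon$ on $g(\cD)$, and $\log\varepsilon<\min J$ for small $\varepsilon$.

The third ingredient raises $J_g$ at every point of a compact set without leaving $\cA$.

\begin{proposition}\label{P:dense}
Let $f\in\cA$, let $K\ne\Sph$ be compact, and let $c<\min_KJ$. Then $f$ is a locally uniform limit in $\D$ of functions $g\in\cA$ with $J_g>c$ on $K$.
\end{proposition}

\begin{proof}
Let $v_0$ be given by Lemma \ref{L:minorant}, and put $v=\max(J_f,v_0)$. Then $v\in\cP$ is continuous, $v<J$ on $\Omega$, and $v>c$ on $K$. The set $E=f(\cD)\cup\{v_0\ge L\}$ is a compact subset of $\Omega$ that contains $\{v>J_f\}$. Choose open sets $G,G'$ with
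\[
E\subset G,\qquad\overline G\subset G',\qquad\overline{G'}\subset\Omega .
\]
Proposition \ref{P:weak} provides $g_n\in\cR$ satisfying \eqref{eq:approximants} with $J_{g_n}\to v$.

Take a chart in which $K\subset\C$. We may assume that no $g_n$ has a pole on $\T$. Choose $\varepsilon>0$ so small that all closed disks of radius $\varepsilon$ centered in $G\cap\C$ lie in $G'$, and that $v^\varepsilon<J$ on $\overline{G'}$. The first requirement can be met because $[z,w]\le|z-w|$, and the second by \eqref{eq:spread} and (P3). Note that $v^\varepsilon\ge v>c$ on $K$. Since $J_{g_n}^\varepsilon\to v^\varepsilon$, it follows from (P3) and \eqref{eq:uniform} that, for large $n$,
\[
J_{g_n}^\varepsilon<J\text{ on }\overline{G'},\qquad J_{g_n}^\varepsilon>c\text{ on }K.
\]
Fix such an $n$ and apply Lemma \ref{L:insert} to $g_n$, $G'$ and $\rho=\varepsilon$. Using (P3) once more, we find $g\in\cR$, as close to $g_n$ as we wish on any compact subset of $\D$, such that
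\[
g(\cD)\subset G',\qquad J_g<J\text{ on }\overline{G'},\qquad J_g>c\text{ on }K.
\]
Then $g\in\cA$. Since $g_n\to f$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:J}]
Suppose first that $f$ has bounded characteristic. Then $J_f$ is a bounded increasing limit of continuous functions $J_{f_r}\ge L$ in $\cP$. So it is admissible by (P4), and $\mu_{f_r}\to\mu_u$ by (P2). Since $f_r\to f$ almost everywhere on $\T$, also $\mu_{f_r}\to\mu_f$. Thus $\mu_f=\mu_u$.

Conversely, let $J$ be admissible. The holomorphic maps from $\D$ to $\Sph$ form a complete metric space under locally uniform convergence. Let $X$ be the closure of $\cA$ in this space, with the constant map $o$ removed. Then $X$ is a non-empty Baire space, $\cA$ is dense in $X$, and each $f\in X$ is non-constant with $f(0)=o$.

Let $f\in X$ be the limit of $g_n\in\cA$. By Lemma \ref{L:continuity} and \eqref{eq:A}, $J_{f_r}=\lim_nJ_{(g_n)_r}\le J$ for each $r<1$. Hence $J_f\le J$, and $f$ has bounded characteristic.

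For a compact set $K\ne\Sph$ and $c<\min_KJ$, let
\[
X(K,c)=\{f\in X:J_f>c\text{ on }K\}.
\]
This set is dense in $X$ by Proposition \ref{P:dense}. It is also open. Indeed, if $f$ belongs to it, the increasing open sets $\{J_{f_r}>c\}$ cover $K$, so one of them contains $K$. By Lemma \ref{L:continuity}, the same is true, with the same $r$, for all functions near $f$.

Let $K$ run through the closures of a countable base of small disks, and let $c$ run through the rational numbers below $\min_KJ$. By Baire's theorem, some $f$ lies in all the sets $X(K,c)$. If $w\in\Sph$ and $c<J(w)$ is rational, lower semicontinuity gives one of these disks with $w\in K$ and $c<\min_KJ$. So $J_f(w)>c$. We conclude that $J_f=J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:counting}]
In every chart, $L+\kappa$ is harmonic off $o$. So $u-L$ is subharmonic off $o$ for $u\in\cP$, and (a) implies (b) by Theorem \ref{T:J} and \eqref{eq:FMT}.

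Assume (b), and let $U$ be the subharmonic function that agrees with $N$ q.e. The function $u=U+L$ is essentially bounded near $o$. By the removable singularity theorem for subharmonic functions, it extends to a member of $\cP$. Put $J=N+L$ off $o$ and $J(o)=\liminf_{w\to o}J(w)$. Then $J$ is admissible, and Theorem \ref{T:J} gives (a).
\end{proof}

From now on we use only the standard chart.

\begin{proof}[Proof of Corollary \ref{C:Frostman}]
For an inner function $I$, the means $\int\log|I_r|\,dm$ tend to minus the mass of its singular measure \cite[Chapter 2]{Duren}. If $\theta(0)=0$, then $\int\log|1-\bar a\theta_r|\,dm=0$. So \eqref{eq:Jensen} gives
\[
J_\theta(a)+\kappa(a)=-s_\theta(a),\qquad a\in\D.
\]
The necessity of the conditions follows from this identity and Frostman's theorem.

Given $s$, put $J=-s-\kappa$ on $\D$ and $J=L$ elsewhere. Then $J\ge L$. This shows that $J$ is lower semicontinuous at the points of $\T$, and hence everywhere. Also $J$ agrees q.e.\ with $\log^+|w|-\kappa(w)$, a member of $\cP$ with measure $m$. Let $\theta$ be given by Theorem \ref{T:J}. Since $N_\theta=0$ outside $\D$ and $\mu_\theta=m$, the function $\theta$ is inner, and $s_\theta=s$.

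It follows that exceptional sets are polar $F_\sigma$ sets, since composing $\theta$ with an automorphism of $\D$ removes the normalization. Conversely, let $E=\bigcup_nK_n$ with $K_n\subset\D$ compact and polar. Choose $c_n\to0$ with $0<c_n\le\log(1/|a|)$ on $K_n$. Then $s=\sup_nc_n\mathbf 1_{K_n}$ satisfies the three conditions, and $\{s>0\}=E$.
\end{proof}

\section{Induced measures}\label{sec:measures}

\subsection{The Smirnov class}
An analytic function $f$ of bounded characteristic lies in $N^+$ if and only if
\[
\gamma(f):=\lim_{r\to1}\int_\T\log^+|f_r|\,dm-\int_\T\log^+|f|\,dm
\]
vanishes. A function in $N^+$ belongs to $H^p$, $0<p\le\infty$, if and only if its boundary values are in $L^p$. See \cite[Section 2.5]{Duren} for both facts. The second one gives the last two assertions of Theorem \ref{T:measures}.

\begin{proof}[Proof of Theorem \ref{T:measures}]
Let $f$ be non-constant, analytic and of bounded characteristic, with $f(0)=0$. Let $u\in\cP$ agree with $J_f$ q.e. Since $\mu_u=\mu_f$, the difference $u+\kappa-p_{\mu_f}$ is constant on $\C$. To find the constant, average over $|w|=1$. By \eqref{eq:Jensen}, the mean of $u+\kappa$ is $\lim_r\int\log^+|f_r|\,dm$. The mean of $p_{\mu_f}$ is $\int\log^+|f|\,dm$. Therefore
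\begin{equation}\label{eq:gamma}
u+\kappa=p_{\mu_f}+\gamma(f).
\end{equation}

Suppose that $f\in N^+$ and $\mu=\mu_f$. By \eqref{eq:Jleu} and \eqref{eq:gamma}, $p_\mu\ge J_f+\kappa$. This gives (i) and (ii). The left side is upper semicontinuous and the right side is lower semicontinuous. So $p_\mu$ is continuous wherever the two sides agree, which proves (iii).

Conversely, assume (i)--(iii), and let $u=\int\kappa\,d\mu+P_\mu$. Then $u=p_\mu-\kappa$ on $\C$ and $u(\infty)=0=L(\infty)$. By (i) and (ii), $u$ is bounded and $u\ge L$. Let $J$ be the largest lower semicontinuous minorant of $u$. Then $J$ is bounded and $J\ge L$. Also $J=u$ wherever $u$ is continuous, so $J$ is admissible by (iii). Theorem \ref{T:J} gives $f$ with $J_f=J$ and $\mu_f=\mu$. Since $N_f(\infty)=J(\infty)=0$, the function $f$ is analytic. By \eqref{eq:gamma}, $\gamma(f)=0$.
\end{proof}

The same argument describes the measures induced by meromorphic functions of bounded characteristic. They are the probability measures $\mu$ on $\Sph$ for which $P_\mu$ is bounded and continuous at quasi-every point. For the sufficiency, take $u=c+P_\mu$ with $c$ so large that $u\ge0$.

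\subsection{Symbols of composition operators}
For a self-map of $\D$, the answer can be read from the part of the measure inside the disk. Given a finite positive measure $\nu$ on $\D$, let
\[
G_\nu(w)=\int_\D\log\left|\frac{1-\bar wz}{z-w}\right|d\nu(z),\qquad w\in\D.
\]

\begin{corollary}\label{C:Green}
There is a non-constant analytic $\varphi\colon\D\to\D$ with $\varphi(0)=0$ and $\mu_\varphi|_\D=\nu$ if and only if $G_\nu(w)\le\log(1/|w|)$ on $\D$, $G_\nu$ is bounded near $0$, and $G_\nu$ is continuous at quasi-every point of $\D$.
\end{corollary}

\begin{proof}
Suppose that $\varphi$ exists. For $w\in\D$ we have $\int\log|1-\bar wz|\,d\mu_\varphi(z)=0$, so $p_{\mu_\varphi}=-G_\nu$ on $\D$. The conditions follow from Theorem \ref{T:measures}.

Conversely, put $p=-G_\nu$ on $\D$ and $p(w)=\log|w|$ for $|w|\ge1$. Then $\log|w|\le p\le\log^+|w|$. So $p$ is continuous at the points of $\T$ and satisfies the sub-mean value inequality there. Hence $p$ is subharmonic on $\C$. It equals $p_\mu$ for a probability measure $\mu$ on $\cD$ with $\mu|_\D=\nu$, and Theorem \ref{T:measures} applies to $\mu$.
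\end{proof}

\begin{example}\label{E:Jensen}
Choose disjoint closed disks $\Delta_j$, $j\ge1$, in $\{1/2<|w|<3/4\}$ whose centers accumulate at every point of the circle $|w|=1/2$. Let $\nu_j$ be the multiple of area measure on a smaller concentric disk for which $\max G_{\nu_j}=1$. If that disk is small enough, then $\nu_j(\D)\le2^{-j}$ and $G_{\nu_j}\le2^{-j-1}$ outside $\Delta_j$.

For $\nu=\sum_j\nu_j$ we have $G_\nu\le3/2$ on $\D$ and $G_\nu\le1/2$ on $|w|=1/2$, while $\sup_{\Delta_j}G_\nu\ge1$. So $G_\nu$ is discontinuous at every point of that circle. By the maximum principle, $cG_\nu\le\log(1/|w|)$ for some $c>0$. The construction in the last proof, applied to $c\nu$, gives a probability measure on $\cD$ that satisfies (i) and (ii) but not (iii). It is not an induced measure.
\end{example}

\section{Further results}\label{sec:further}

Write $M(r,\psi)=\max_{|z|=r}|\psi(z)|$. The Blaschke products of Jones show that the solution of (\textbf{Q1}) for self-maps can always be taken to grow as slowly as we like.

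\begin{proposition}\label{P:slow}
Let $N$ satisfy condition {\rm(b)} of Theorem \ref{T:counting} and vanish outside $\D$. Let $\omega\colon[0,1)\to(0,1)$ satisfy $\omega(r)\to1$ as $r\to1$. There is an analytic $\psi\colon\D\to\D$ with $\psi(0)=0$, $N_\psi=N$, and $M(r,\psi)\le\omega(r)$ for all $r$ close to $1$.
\end{proposition}

\begin{proof}
We follow \cite[Section 2.2]{CDS}, adding a lower bound on a sequence of circles. For $n\ge1$ let $\varepsilon_n=2^{-n-2}$ and $a_n=1-2\varepsilon_n$. Choose $r_n\uparrow1$ with $\omega\ge1-\varepsilon_n$ on $[r_n,1)$. Consider
\[
B(z)=z\prod_{n\ge1}B_n(z),\qquad B_n(z)=\frac{z^{k_n}+a_n}{1+a_nz^{k_n}} .
\]
The product converges locally uniformly, since $|1-B_n(z)|\le4\varepsilon_n/(1-|z|)$. We choose the exponents together with radii $t_n$, starting from $t_0=0$. First take $k_n$ with $\max(r_{n+1},t_{n-1})^{k_n}<\varepsilon_n$. Then take $t_n\in(\max(r_n,t_{n-1}),1)$ with $|zB_1\cdots B_n|\ge1-\varepsilon_n$ on $|z|=t_n$.

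For $r_n\le r\le r_{n+1}$ we get $M(r,B)\le a_n+\varepsilon_n\le\omega(r)$. On $|z|=t_n$ we have $|B_j|\ge1-3\varepsilon_j$ for $j>n$, so $\min_{|z|=t_n}|B|\to1$. Jensen's formula for $(B-a)/(1-\bar aB)$ on these circles gives $N_B(a)=\log(1/|a|)$ for every $a\in\D\setminus\{0\}$.

Let $\varphi$ be given by Theorem \ref{T:counting}, and put $\psi=\varphi\circ B$. Then $|\psi|\le|B|$ by the Schwarz lemma, and $N_\psi(w)=\sum_{\varphi(a)=w}N_B(a)=N(w)$.
\end{proof}

Our description also shows that no new distributions appear in higher dimensions.

\begin{proposition}
Let $F$ be a non-constant bounded analytic function on the unit ball or the unit polydisk of $\C^n$, with $F(0)=0$. Let $\mu$ be the distribution of its boundary values with respect to the normalized invariant measure $\tau$ on the sphere or the torus, respectively. Then $\mu=\mu_f$ for some $f\in H^\infty$ of one variable.
\end{proposition}

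\begin{proof}
Assume that $|F|\le1$, and put $F_\zeta(z)=F(z\zeta)$. Let $Q$ be a non-zero homogeneous term of $F$, of degree $d\ge1$. Suppose that $Q(\zeta)\ne0$ and $|w|\le1$. By Cauchy's estimate, $|F_\zeta-w|\ge2^{-d}|Q(\zeta)|$ somewhere on $|z|=1/2$. Apply Harnack's inequality to the least harmonic majorant of $\log(|F_\zeta-w|/2)\le0$. By \eqref{eq:Jensen}, this gives
\[
J_{F_\zeta}(w)\ge3\log|Q(\zeta)|-C_d .
\]
The same bound holds for $|w|>1$, where $J_{F_\zeta}=L$. The function $\log|Q|$ is $\tau$-integrable. By Fatou's lemma, $J=\int J_{F_\zeta}\,d\tau(\zeta)$ is bounded and lower semicontinuous. Also $J\ge L$, with equality outside $\D$.

Let $\mu_r$ be the distribution of $F(r\zeta)$. Since $\tau$ is invariant under multiplication by unimodular scalars, $J$ is the increasing limit of the functions $p_{\mu_r}-\kappa\in\cP$. By (P2) and (P4), $J$ is admissible with $\mu_u=\lim\mu_r=\mu$. Theorem \ref{T:J} gives the function $f$.
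\end{proof}

\section{Final remarks}\label{sec:final}

The category argument says nothing about the boundary regularity of the solutions, and it relies on potential theory in one complex dimension. The following questions are not answered here.

\begin{itemize}
\item[(\textbf{Q3})] Which measures are induced by functions in the disk algebra, or by functions that satisfy a given H\"older condition?
\item[(\textbf{Q4})] Which measures on $\C^n$, $n\ge2$, are induced by bounded analytic maps from $\D$ to $\C^n$? By \cite{FGLQ}, Haar measure on $\T^2$ is one of them.
\item[(\textbf{Q5})] For $\alpha>1$, which functions have the form $\sum_{\varphi(z)=w}(\log(1/|z|))^\alpha$? These sums replace $N_\varphi$ on weighted Bergman spaces \cite{Shapiro}.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Bishop} C. J. Bishop, \emph{Orthogonal functions in $H^\infty$}, Pacific J. Math. \textbf{220} (2005), 1--31.

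\bibitem{Bourdon} P. S. Bourdon, \emph{Rudin's orthogonality problem and the Nevanlinna counting function}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1187--1192.

\bibitem{BS} S. Bu and W. Schachermayer, \emph{Approximation of Jensen measures by image measures under holomorphic functions and applications}, Trans. Amer. Math. Soc. \textbf{331} (1992), 585--608.

\bibitem{CDS} F. J. Cruz-Zamorano, E. Dellepiane and D. Seco, \emph{Compact and Hilbert--Schmidt composition operators on weighted Hardy spaces}, arXiv:2610.40148 (2026).

\bibitem{DM} B. Dacorogna and P. Marcellini, \emph{Implicit Partial Differential Equations}, Birkh\"auser, Boston, 1999.

\bibitem{Duren} P. L. Duren, \emph{Theory of $H^p$ Spaces}, Academic Press, New York, 1970.

\bibitem{Frostman} O. Frostman, \emph{Potentiel d'\'equilibre et capacit\'e des ensembles avec quelques applications \`a la th\'eorie des fonctions}, Medd. Lunds Univ. Mat. Sem. \textbf{3} (1935), 1--118.

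\bibitem{FGLQ} X. Fu, K. Guo, D. Li and Y. Qiu, \emph{On the existence of independent inner functions}, arXiv:2610.29198 (2026).

\bibitem{Hayman} W. K. Hayman, \emph{Meromorphic Functions}, Clarendon Press, Oxford, 1964.

\bibitem{Lehto} O. Lehto, \emph{A majorant principle in the theory of functions}, Math. Scand. \textbf{1} (1953), 5--17.

\bibitem{LZ} D. H. Luecking and K. Zhu, \emph{Composition operators belonging to the Schatten ideals}, Amer. J. Math. \textbf{114} (1992), 1127--1145.

\bibitem{MP} R. McLaughlin and G. Piranian, \emph{The exceptional set of an inner function}, \"Osterreich. Akad. Wiss. Math.-Naturwiss. Kl. S.-B. II \textbf{185} (1976), 51--54.

\bibitem{Poletsky} E. A. Poletsky, \emph{Holomorphic currents}, Indiana Univ. Math. J. \textbf{42} (1993), 85--144.

\bibitem{Ransford} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, Cambridge, 1995.

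\bibitem{Rudin} W. Rudin, \emph{A generalization of a theorem of Frostman}, Math. Scand. \textbf{21} (1967), 136--143.

\bibitem{Shapiro} J. H. Shapiro, \emph{The essential norm of a composition operator}, Ann. of Math. (2) \textbf{125} (1987), 375--404.

\bibitem{Sundberg} C. Sundberg, \emph{Measures induced by analytic functions and a problem of Walter Rudin}, J. Amer. Math. Soc. \textbf{16} (2003), 69--90.

\end{thebibliography}

\end{document}
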